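\documentclass[11pt,a4paper,oneside,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\Pa}{\mathcal{P}}
\newcommand{\LG}{\mathcal{L}\Gamma}
\newcommand{\C}{\mathbb{C}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\wk}{{1,\infty}}
\renewcommand{\Re}{\operatorname{Re}}

\title[Boolean cumulants and singular integrals]{Boolean cumulants and singular integrals on hyperbolic groups and free products}
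\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We use Boolean cumulants to prove weak type $(1,1)$ estimates in non-commutative harmonic analysis. The free Hilbert transforms of Mei and Ricard are shown to be of weak type $(1,1)$ on every tracial amalgamated free product, which gives the optimal growth of their $L^p$ norms. We also obtain a H\"ormander--Mikhlin theorem on every hyperbolic group. A symbol whose oscillation decays like the power $-\alpha$ of the Gromov product is a multiplier of weak type $(1,1)$ if $\alpha>3/2$, and an $L^p$ multiplier if $\alpha>3|1/p-1/2|$. Neither threshold can be lowered.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Non-commutative harmonic analysis studies Fourier series $f=\sum_g f(g)\lambda(g)$ indexed by a discrete group $\Gamma$. Such a series is a random variable in the group von Neumann algebra $\LG$, with expectation $\tau(f)=f(e)$, and its size is measured in the spaces $L^p(\LG)$, see \cite{PX03}. A central task is to find the symbols $m\colon\Gamma\to\C$ for which the \emph{Fourier multiplier}
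\[
T_mf=\sum_{g\in\Gamma}m(g)f(g)\lambda(g)
\]
is bounded on these spaces.

The basic example is the Hilbert transform, where $\Gamma=\mathbb{Z}$ and $m$ is the sign. It is unbounded on $L^1$, but Kolmogorov \cite{Kol25} proved that it is of \emph{weak type} $(1,1)$. The $L^p$ bounds follow, with their true order $p^2/(p-1)$. Randrianantoanina \cite{Ran98} extended Kolmogorov's theorem to finite maximal subdiagonal algebras, which covers the sign of a left order on a group.

In a free product the sign is replaced by the first letter of a reduced word. Motivated by a question of Ozawa \cite{Oza10}, Mei and Ricard \cite{MR17} proved that the resulting \emph{free Hilbert transforms} are bounded on $L^p$ for $1<p<\infty$. Their tool is a version of Cotlar's identity. Gonz\'alez-P\'erez, Parcet and Xia \cite{GPX22} characterized the symbols satisfying that identity and produced them from actions on trees and tree-like spaces. Mei, Ricard and Xu \cite{MRX22} developed a H\"ormander--Mikhlin theory on free groups and free products.

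These works leave two problems. The first is the endpoint: \emph{are the free Hilbert transforms of weak type $(1,1)$?} Cotlar's identity passes from $p$ to $2p$. It says nothing about $p=1$, and it gives $L^p$ norms of order $(p^2/(p-1))^{\gamma}$ with $\gamma=\log_2(1+\sqrt2)>1$. The second problem is to dispense with the tree: \emph{is a regular function on the Gromov compactification of a hyperbolic group an $L^p$ multiplier?} The rapid decay property \cite{Haa79,Jol90,dlH88} handles symbols that decay at infinity. The methods above, and the cocycle method of \cite{JMP14}, need a non-trivial action on a tree-like space or on a Euclidean space, and groups with property (T) have none. To our knowledge both problems have remained open, though we cannot exclude overlap with very recent preprints. We solve both.

Our method is related to the work of Arizmendi, C\'ebron and Gilliers \cite{ACG23} on cyclic conditional freeness. They transport a vector state, which need not be tracial, to a tracial functional by means of its \emph{Boolean cumulants} \cite{SW97}. These cumulants are computed by compressing to the orthogonal complement of the vector, and the tracial functionals involved are governed by their values on cyclically alternating words. A similar structure appears in a product $x^*y$. The terms in which $x^*$ is cancelled by $y$ form the moment series of a vector functional on a Fock space. We place this series in a finite von Neumann algebra, in such a way that only cyclically alternating words contribute to its diagonal. The trace then bounds the $L^2$ norm of the Boolean cumulant series, and this gives the weak type estimate.

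Some ingredients have earlier sources. The function $F/(t+F)$ of a Herglotz function $F$ occurs in classical proofs of Kolmogorov's theorem and in \cite{Ran98}. Herglotz functions on Fock space were studied by Popescu \cite{Pop09} and by Jury and Martin \cite{JM17}. Splitting a product according to its cancellations goes back to Haagerup \cite{Haa79}, and paraproducts on free products appear in \cite{MR17}.

\subsection{Main Contributions}
Let $N$ be a von Neumann algebra with a faithful normal finite trace $\tau$. For $Z\in L^2(N)$ and $s>0$, set
\[
d_s(Z)=\tau\big(\1_{(s,\infty)}(|Z|)\big),\qquad \|Z\|_{\wk}=\sup_{s>0}\,s\,d_s(Z).
\]
A bounded operator $T$ on $L^2(N)$ is of \emph{weak type $(1,1)$ with constant $A$} if $\|Tf\|_{\wk}\le A\|f\|_1$ for all $f\in L^2(N)$.

We begin with hyperbolic groups. Fix a finite symmetric generating set of $\Gamma$, with word length $|\cdot|$ and distance $d(g,h)=|g^{-1}h|$. The Gromov product is
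\[
(g|h)_k=\tfrac12\big(d(k,g)+d(k,h)-d(g,h)\big),\qquad (g|h)=(g|h)_e.
\]

\begin{definition}[Regular symbols]
For $\alpha>0$ and $m\colon\Gamma\to\C$, we set
\[
\|m\|_{(\alpha)}=\sup_g|m(g)|+\sup_{g,h}\,\big(1+(g|h)\big)^{\alpha}\,|m(g)-m(h)|.
\]
\end{definition}

\begin{example}
This norm is finite for every $\alpha$ if $m$ is H\"older continuous for a visual metric on the Gromov compactification. For instance, let $\Gamma$ be a cocompact lattice of isometries of the Poincar\'e ball and let $\Omega$ be a H\"older function on the unit sphere. One may take $m(g)=\Omega(g0/\|g0\|)$, with arbitrary values when $g0=0$. The coordinate functions $\Omega$ give analogues of the Riesz transforms.
\end{example}

\begin{theorem}\label{th:hyp}
Let $\Gamma$ be a hyperbolic group and suppose that $\|m\|_{(\alpha)}<\infty$.
\begin{enumerate}
\item If $\alpha>3/2$, then $T_m$ is of weak type $(1,1)$ with constant $C\|m\|_{(\alpha)}$, and
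\[
\|T_m\|_{L^p\to L^p}\le C\,\frac{p^2}{p-1}\,\|m\|_{(\alpha)},\qquad 1<p<\infty.
\]
Here $C$ depends only on $\Gamma$, the generating set and $\alpha$.
\item If $1<p<\infty$ and $\alpha>3\,|1/p-1/2|$, then $T_m$ is bounded on $L^p(\LG)$.
\end{enumerate}
\end{theorem}
\begin{proof}
See Section \ref{sec:proofhyp} for (1) and Section \ref{sec:interp} for (2).
\end{proof}

The compactness property that Ozawa asked about, proved in \cite{MR17} for free groups, therefore holds for all hyperbolic groups.

\begin{corollary}
Let $\Gamma$ be hyperbolic, $\|m\|_{(\alpha)}<\infty$ with $\alpha>3/2$, $x\in\LG$ and $2\le p<\infty$. Then $a\mapsto T_m(ax)-T_m(a)x$ maps the unit ball of $\LG$ to a relatively compact subset of $L^p(\LG)$.
\end{corollary}
\begin{proof}
For $x=\lambda(g)$ the map is $a\mapsto T_{m(\cdot\,g)-m}(a)\lambda(g)$, and this symbol tends to $0$ at infinity. The image of the ball is thus relatively compact in $L^2$. It is bounded in $L^{2p}$, hence relatively compact in $L^p$. For general $x$, approximate in $L^{2p}$ by elements of $\C\Gamma$ and use $\|T_m(ax)-T_m(a)x\|_p\le C\|a\|\,\|x\|_{2p}$.
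\end{proof}

We turn to free products. Our result needs only the following structure, in which the two indices record the first and the last letter of a word. Let $(M,\tau)$ be a von Neumann algebra with a faithful normal tracial state.

\begin{definition}[Alternating decomposition]\label{def:alt}
An \emph{alternating decomposition} of $M$ consists of a unital $*$-subalgebra $\B$ and of subspaces $\A_{ij}\subset M$, $i,j\in\{1,2\}$, such that
\begin{enumerate}
\item these five spaces are orthogonal in $L^2(M)$, and their sum $\A$ is a weak$^*$ dense $*$-subalgebra of $M$,
\item $\A_{ij}^*=\A_{ji}$ and $\B\A_{ij}\B\subset\A_{ij}$,
\item $\A_{ij}\A_{kl}\subset\A_{il}$ whenever $j\ne k$.
\end{enumerate}
We write $E$ and $P_{ij}$ for the orthogonal projections onto the closures of $\B$ and $\A_{ij}$ in $L^2(M)$.
\end{definition}

\begin{theorem}\label{th:alt}
For every alternating decomposition, $P_{11}+P_{12}$ is of weak type $(1,1)$ with constant $18$.
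\end{theorem}
\begin{proof}
See Section \ref{sec:proofalt}.
\end{proof}

Let $M$ be the tracial free product of a family $(M_i)$ with amalgamation over $B$. A reduced word is a product $a_1\cdots a_n$, $n\ge1$, where $a_k\in M_{i_k}$ has conditional expectation zero onto $B$ and $i_k\neq i_{k+1}$. Let $L_i$ be the orthogonal projection onto the closed span of the reduced words with $i_1=i$. Given contractions $\varepsilon_i$ in the centre of $B$, the free Hilbert transform is $H_\varepsilon=\sum_i\varepsilon_iL_i$.

\begin{corollary}\label{cor:free}
There is an absolute constant $C$ such that every $H_\varepsilon$ is of weak type $(1,1)$ with constant $C$, and has norm at most $Cp^2/(p-1)$ on $L^p(M)$ for $1<p<\infty$.
\end{corollary}

\begin{corollary}\label{cor:cotlar}
Let $\Gamma_0$ be a subgroup of a discrete group $\Gamma$. Let $m\colon\Gamma\to\C$ be invariant under left and right multiplication by $\Gamma_0$, with $|m|\le1$, and assume the Cotlar condition
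\begin{equation}\label{eq:cotlar}
\big(m(g^{-1})-m(h)\big)\big(m(gh)-m(g)\big)=0,\qquad g,h\notin\Gamma_0 .
\end{equation}
Then $T_m$ satisfies the conclusions of Corollary \ref{cor:free}.
\end{corollary}
\begin{proof}[Proof of both corollaries]
See Section \ref{sec:cors}.
\end{proof}

Condition \eqref{eq:cotlar} is the one found in \cite{GPX22}. It holds, with $\Gamma_0=\{e\}$, for every function of the first letter on a free group of any rank. The next statement shows that our estimates are sharp.

\begin{proposition}\label{prop:sharp}
Let $\Gamma=\mathbb{F}_2$ with its standard generators.
\begin{enumerate}
\item The order $p^2/(p-1)$ in Theorem \ref{th:hyp} and in Corollaries \ref{cor:free} and \ref{cor:cotlar} cannot be improved.
\item If $\alpha<3|1/p-1/2|$, some $m$ with $\|m\|_{(\alpha)}<\infty$ is not an $L^p$ multiplier. If $\alpha<3/2$, some such $m$ is not of weak type $(1,1)$.
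\end{enumerate}
\end{proposition}
\begin{proof}
See Section \ref{sec:sharp}.
\end{proof}

\begin{remark}
Tensoring an alternating decomposition with a matrix algebra gives another one. The bounds of Corollaries \ref{cor:free} and \ref{cor:cotlar} are therefore complete bounds. We make no such claim in Theorem \ref{th:hyp}, and we do not treat the critical values of $\alpha$.
\end{remark}

\subsection{Organization of the paper}
Section \ref{sec:boolean} introduces the Boolean transform and derives weak type estimates from it. Section \ref{sec:alt} applies them to alternating decompositions. In Section \ref{sec:hyp} we build the Fock space from a geodesic automaton and prove the first part of Theorem \ref{th:hyp}. Section \ref{sec:Lp} contains the second part and the examples showing optimality.

\section{Boolean cumulants and weak type estimates}\label{sec:boolean}

\subsection{Background and notation}
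We write $\langle a,b\rangle=\tau(b^*a)$. Matrices over a tracial algebra carry the unnormalized trace ${\rm Tr}\otimes\tau$, still denoted $\tau$. For $Z,Z'\in L^2(N)$ and $a,b\in N$ one has \cite{FK86}
\[
d_{s+s'}(Z+Z')\le d_s(Z)+d_{s'}(Z'),\quad d_s(Z)\le s^{-p}\|Z\|_p^p,\quad \|aZb\|_{\wk}\le\|a\|\,\|Z\|_{\wk}\|b\|.
\]
The first two inequalities show that $\|\cdot\|_{\wk}$ is lower semicontinuous on $L^2(N)$. Splitting $s$ in proportion to the numbers $\|Z_k\|_{\wk}^{1/2}$, we get
\begin{equation}\label{eq:triangle}
\Big\|\sum_kZ_k\Big\|_{\wk}^{1/2}\le\sum_k\|Z_k\|_{\wk}^{1/2}
\end{equation}
for every series converging in $L^2(N)$.

\begin{lemma}\label{lem:reduction}
Let $T$ be a bounded operator on $L^2(N)$.
\begin{enumerate}
\item Let $\A\subset N$ be a weak$^*$ dense unital $*$-subalgebra. If $\|T(x^*y)\|_{\wk}\le A$ for all $x,y\in\A$ with $\|x\|_2,\|y\|_2\le1$, then $T$ is of weak type $(1,1)$ with constant $A$.
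\item If $\|T\|\le A$ and both $T$ and $T^*$ are of weak type $(1,1)$ with constant $A$, then $\|T\|_{L^p\to L^p}\le CAp^2/(p-1)$ for $1<p<\infty$, with $C$ absolute.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Write $f=u|f|\in L^2$ as $x^*y$, with $x=|f|^{1/2}u^*$ and $y=|f|^{1/2}$. Both belong to $L^4$, and $\|x\|_2\|y\|_2=\|f\|_1$. By Kaplansky's theorem they are $L^4$ limits of elements $x_n,y_n$ of $\A$. Then $x_n^*y_n\to f$ in $L^2$, and lower semicontinuity concludes.

(2) This is Marcinkiewicz's argument. Take $A=1$. Cutting $|f|$ at the level $s$ gives
\[
d_{2s}(Tf)\le s^{-1}\tau\big(|f|\1_{|f|>s}\big)+s^{-2}\tau\big(|f|^2\1_{|f|\le s}\big).
\]
Integration yields $\|Tf\|_p^p\le p2^p\big(\frac1{p-1}+\frac1{2-p}\big)\|f\|_p^p$ for $1<p<2$. This settles $p\le3/2$. Duality settles $p\geq3$, and complex interpolation \cite{PX03} settles the rest.
\end{proof}

\subsection{The Boolean transform}

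\begin{definition}
An \emph{analytic subalgebra} of $N$ is a subalgebra $\T=\D\oplus\T_0$, where $\D$ is a unital $*$-subalgebra of $N$ and $\T_0$ is a two-sided ideal of $\T$ orthogonal to $\D$. We write $H^2$ for the closure of $\T$ in $L^2(N)$, and $\xi_0$ for the orthogonal projection of $\xi\in H^2$ onto the closure of $\D$. An element $F\in\T$ is \emph{Herglotz} if $F_0\ge0$ and
\[
\Re\langle F\xi,\xi\rangle\ge0\qquad\text{for all }\xi\in\T .
\]
\end{definition}

Positivity is required on $\T$ only, so $F+F^*$ need not be positive in $N$. This is the point at which we depart from the subdiagonal setting of \cite{Ran98}. Note that $\tau(\xi)=\tau(\xi_0)$ and $(F\xi)_0=F_0\xi_0$ for $F\in\T$ and $\xi\in H^2$.

\begin{proposition}\label{prop:boolean}
Let $F$ be Herglotz and $t>0$. There is a unique $W_t\in H^2$, the \emph{Boolean transform} of $F$, such that $F(1-W_t)=tW_t$. It satisfies
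\[
\|W_t\|_2^2\le\tau(W_t)\le\tau(F)/t .
\]
\end{proposition}
\begin{proof}
Left multiplication by $F$ is a bounded operator on $H^2$ with non-negative real part. Hence $t+F$ is invertible on $H^2$, and $(t+F)W=F$ has a unique solution $W=W_t$. Projecting onto $\D$ gives $W_0=(t+F_0)^{-1}F_0$. So $\tau(W)$ is real and at most $\tau(F)/t$. Finally,
\[
0\le\Re\langle F(1-W),1-W\rangle=t\Re\langle W,1-W\rangle=t\big(\tau(W)-\|W\|_2^2\big).\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:cheb}
For $Z\in N$, $W\in L^2(N)$ and $s>0$,
\[
d_s(Z)^{1/2}\le\|W\|_2+s^{-1}\|Z(1-W)\|_2 .
\]
\end{lemma}
\begin{proof}
The projection $\pi=\1_{(s,\infty)}(|Z|)$ satisfies $\pi\le s^{-2}Z^*Z$. Hence $\|\pi(1-W)\|_2\le s^{-1}\|Z(1-W)\|_2$. Now take $L^2$ norms in $\pi=\pi W+\pi(1-W)$.
\end{proof}

\begin{corollary}\label{cor:kolm}
Every Herglotz element satisfies $\|F\|_{\wk}\le4\tau(F)$.
\end{corollary}
\begin{proof}
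With $Z=F$ and $W=W_s$, Lemma \ref{lem:cheb} gives $d_s(F)\le4\|W_s\|_2^2\le4\tau(F)/s$.
\end{proof}

\begin{remark}
Here is the link with \cite{ACG23}. Let $\T$ be the span of the positive words in a free group, and let $y$ be a finitely supported unit vector on these words. For each generator $a$, set $(V_ay)(c)=y(ca)$. The moment series of the state $\varphi=\langle\,\cdot\,y,y\rangle$,
\[
F=\tfrac12+\sum_{n\ge1}\sum_{a_1,\dots,a_n}\varphi(V_{a_1}\cdots V_{a_n})\,\lambda(a_1\cdots a_n),
\]
is Herglotz, by the computation in Lemma \ref{lem:moment} below. By the Boolean moment-cumulant formula, the non-constant coefficients of $2W_{1/2}$ are the Boolean cumulants
\[
\beta^{\varphi}(V_{a_1},\dots,V_{a_n})=\langle V_{a_1}qV_{a_2}q\cdots qV_{a_n}y,y\rangle,
\]
where $q$ is the projection onto $y^\perp$. This compression formula underlies the multivariate inverse Markov--Krein transform of \cite{ACG23}. Proposition \ref{prop:boolean} says that the squared moduli of these cumulants sum to at most $1$. Other values of $t$ replace $q$ by $1-(t+\frac12)^{-1}(1-q)$.
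\end{remark}

\section{Free products and alternating decompositions}\label{sec:alt}

\subsection{Proof of Theorem \ref{th:alt}}\label{sec:proofalt}
We write $\bar\imath=3-i$ and $\A_{\bullet j}=\A_{1j}+\A_{2j}$. The map $E$ is the trace-preserving conditional expectation onto $\B''$.

\begin{lemma}\label{lem:components}
Let $u\in\A_{\bullet i}$ and $v\in\A_{\bullet j}$. Then $P_{\bar\imath\bar\jmath}(u^*v)=0$. If $i\ne j$, then also $E(u^*v)=0$.
\end{lemma}
\begin{proof}
We have $\langle u^*v,w\rangle=\langle v,uw\rangle$. If $w\in\A_{\bar\imath\bar\jmath}$, then $uw\in\A_{\bullet\bar\jmath}$, which is orthogonal to $v$. If $w\in\B$, then $uw\in\A_{\bullet i}$.
\end{proof}

Let $x,y\in\A$ with $\|x\|_2,\|y\|_2\le1$. Write $x=x_0+x_1+x_2$ with $x_0\in\B$ and $x_j\in\A_{\bullet j}$, and likewise for $y$. Set
\[
(Y_1,Y_2,Y_3,Y_4)=(x_1,x_2,y_1,y_2),\qquad (p_1,p_2,p_3,p_4)=(1,2,1,2),
\]
so that $Y_a\in\A_{\bullet p_a}$. In $N=M_4(M)$, let $\D$ consist of the matrices with entries in $\B$ such that $\xi_{ab}=0$ when $p_a\ne p_b$. Let $\T_0$ consist of the matrices with $\xi_{ab}\in\A_{\bar p_ap_b}$. By Definition \ref{def:alt}, $\T=\D\oplus\T_0$ is an analytic subalgebra. Define $F\in\T$ by
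\[
F_{ab}=\tfrac12E(Y_a^*Y_b)+P_{\bar p_ap_b}(Y_a^*Y_b).
\]

\begin{lemma}
The element $F$ is Herglotz and $\tau(F)\le1$.
\end{lemma}
\begin{proof}
The matrix $G=(Y_a^*Y_b)_{a,b}$ is positive. Hence $F_0=\frac12({\rm id}\otimes E)(G)\ge0$, and $\tau(F)=\frac12\sum_a\|Y_a\|_2^2\le1$. Since
\[
(F^*)_{ab}=\tfrac12E(G_{ab})+P_{p_a\bar p_b}(G_{ab}),
\]
Lemma \ref{lem:components} shows that $R=G-F-F^*$ has entries $R_{ab}\in\A_{p_ap_b}$. Let $\xi\in\T$. Then $R_{ab}\xi_{bc}\in\A_{p_a1}+\A_{p_a2}$, and this space is orthogonal to $\xi_{ac}\in\B+\A_{\bar p_ap_c}$. Thus $\langle R\xi,\xi\rangle=0$, and $2\Re\langle F\xi,\xi\rangle=\langle G\xi,\xi\rangle\ge0$.
\end{proof}

Set $L=P_{11}+P_{12}$. The bimodule property gives $L(x_0^*y)=x_0^*Ly$, $L(x_1^*y_0)=x_1^*y_0$ and $L(x_2^*y_0)=0$. For $j=1,2$, Lemma \ref{lem:components} gives
\[
L(x_1^*y_j)=x_1^*y_j-E(x_1^*y_j)-P_{2j}(x_1^*y_j),\qquad L(x_2^*y_j)=P_{1j}(x_2^*y_j).
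\]
Adding these identities, we find
\[
L(x^*y)=\Big[x_0^*Ly+x_1^*y-\tfrac12E(x_1^*y_1+x_2^*y_2)\Big]+\Big[F_{23}+F_{24}-F_{13}-F_{14}\Big].
\]
The first bracket has $L^1$ norm at most $\sqrt2+\frac12\le2$. The second is obtained by multiplying $F$ by the row $(-1,1,0,0)$ and the column $(0,0,1,1)^{T}$, each of norm $\sqrt2$. By Corollary \ref{cor:kolm}, its weak norm is at most $8$. By \eqref{eq:triangle}, $\|L(x^*y)\|_{\wk}\le(\sqrt2+\sqrt8)^2=18$. Lemma \ref{lem:reduction}(1) ends the proof. \qed

\subsection{Proof of Corollaries \ref{cor:free} and \ref{cor:cotlar}}\label{sec:cors}
Both classes of operators consist of contractions of $L^2$ and are closed under adjoints. By Lemma \ref{lem:reduction}(2), it is enough to prove the weak type estimates.

Suppose first that each $\varepsilon_i$ is a projection. Put $z_i^1=\varepsilon_i$ and $z_i^2=1-\varepsilon_i$. Let $\B=B$, and let $\A_{kl}$ be the span of the elements $z^k_{i_1}a_1\cdots a_nz^l_{i_n}$, where $a_1\cdots a_n$ is reduced. These spaces lie in distinct joint eigenspaces of the projection $H_\varepsilon$ and of its right-handed analogue. This gives (1) in Definition \ref{def:alt}, and (2) holds because the $z_i^k$ are central in $B$. For (3), multiply an element ending with $z_i^l$ by one starting with $z_j^k$, where $l\ne k$. If $i=j$ the product vanishes. If $i\neq j$ it is a reduced word of the required form. Since $H_\varepsilon=P_{11}+P_{12}$, Theorem \ref{th:alt} applies.

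If $0\le\varepsilon_i\le1$, write $\varepsilon_i=\sum_{n\ge1}2^{-n}z_{i,n}$ with projections $z_{i,n}$ in the centre of $B$. By \eqref{eq:triangle}, the weak type constant of $H_\varepsilon$ is at most $18(\sum_n2^{-n/2})^2$. A general $\varepsilon$ is a combination of four such families with coefficients $\pm1,\pm{\rm i}$. This proves Corollary \ref{cor:free}.

For Corollary \ref{cor:cotlar}, fix $S\subset\C$. Put $\chi(g)=1$ if $m(g)\in S$, and $\chi(g)=2$ otherwise. Let $\B=\C\Gamma_0$ and
\[
\A_{ij}={\rm span}\{\lambda(g):\ g\notin\Gamma_0,\ \chi(g)=i,\ \chi(g^{-1})=j\}.
\]
Conditions (1) and (2) are clear. Let $g,h\notin\Gamma_0$ with $\chi(g^{-1})\ne\chi(h)$. Then $m(g^{-1})\ne m(h)$, so $gh\notin\Gamma_0$ by right invariance. Applying \eqref{eq:cotlar} to $(g,h)$ and to $(h^{-1},g^{-1})$ gives $m(gh)=m(g)$ and $m((gh)^{-1})=m(h^{-1})$. This is (3). So the indicator of $\{g\notin\Gamma_0:m(g)\in S\}$ is a multiplier of weak type $(1,1)$ with constant $18$. We expand the positive and negative parts of $\Re m$ and $\operatorname{Im}m$ in base $2$ as before. The remaining operator $m(e)E$ is a contraction of $L^1$. \qed

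\section{Hyperbolic groups}\label{sec:hyp}

\subsection{Background and notation for geodesic paths}
Fix an integer $\delta\ge0$ such that
\begin{equation}\label{eq:hyp}
(g|h)_a\ge\min\{(g|k)_a,(k|h)_a\}-\delta,\qquad a,g,h,k\in\Gamma .
\end{equation}
We use Cannon's theorem \cite{Can84}, in the form given in \cite[Chapter 9]{GH90}. There is a finite directed graph, with vertex set $Q$, a base vertex $o$ and edges labelled by generators, having the following properties. Write $\bar w\in\Gamma$ for the product of the labels along a path $w$, and $|w|$ for its number of edges. Then $w\mapsto\bar w$ is a bijection from the paths starting at $o$ onto $\Gamma$, and $|\bar w|=|w|$ for these paths.

We may assume that every vertex can be reached from $o$. Let $\Pa(q)$ be the set of paths starting at $q$, and $\Pa(q,q')$ the set of those ending at $q'$. The empty path at $q$ belongs to $\Pa(q,q)$. On each $\Pa(q)$ the map $w\mapsto\bar w$ is injective and preserves length. We identify functions on $\Gamma$ with functions on $\Pa(o)$.

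Let $\kappa$ be the cardinality of a ball of radius $4\delta+2$, and set $K=(\kappa|Q|)^{1/2}$.

\begin{lemma}\label{lem:count}
Given $a,b\in\Gamma$ and $r\ge0$, at most $\kappa$ elements $k$ satisfy $d(a,k)=r$ and $(a|b)_k\le\delta+1$.
\end{lemma}
\begin{proof}
Such an element satisfies $(k|b)_a=r-(a|b)_k\ge r-\delta-1$. For two of them, \eqref{eq:hyp} gives $(k|k')_a\ge r-2\delta-1$, that is, $d(k,k')\le4\delta+2$.
\end{proof}

\begin{definition}
A pair $i=(g_i,q_i)\in\Gamma\times Q$ is \emph{admissible} if $(e|g_i\bar w)_{g_i}\le\delta$ for all $w\in\Pa(q_i)$. Equivalently, $|g_i\bar w|\ge|g_i|+|w|-2\delta$ for all these $w$.
\end{definition}

Let $I_r$ be a set of admissible pairs with $|g_i|=r$. By Lemma \ref{lem:count}, the map $(i,w)\mapsto g_i\bar w$, defined for $i\in I_r$ and $w\in\Pa(q_i)$, is at most $K^2$-to-one. Hence, for any coefficients $a_i(w)$,
\begin{equation}\label{eq:mult}
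\Big\|\sum_{i\in I_r}\sum_{w\in\Pa(q_i)}a_i(w)\lambda(g_i\bar w)\Big\|_2\le K\Big(\sum_{i,w}|a_i(w)|^2\Big)^{1/2}.
\end{equation}

\subsection{Moment series on the path algebra}
Let $J$ be a finite set, with a vertex $q_j\in Q$ attached to each $j\in J$. Let $\T\subset M_J(\LG)$ consist of the matrices whose entries are finite sums
\[
\xi_{ij}=\sum_{w\in\Pa(q_i,q_j)}\xi_{ij}(w)\lambda(\bar w).
\]
The coefficients are unique, $\|\xi\|_2^2=\sum_{i,j,w}|\xi_{ij}(w)|^2$, and the product corresponds to concatenation of paths. So $\T$ is an analytic subalgebra, with $\D$ supported on the empty paths and $\T_0$ on the others. Put $\epsilon(w)=\frac12$ if $w$ is empty and $\epsilon(w)=1$ otherwise.

\begin{lemma}\label{lem:moment}
For $j\in J$, let $Y_j$ be a finitely supported function on $\Pa(o,q_j)$. Define $F\in\T$ by
\[
F_{ij}(w)=\epsilon(w)\sum_{c\in\Pa(o,q_i)}\overline{Y_i(c)}\,Y_j(cw).
\]
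Then $F$ is Herglotz and $\tau(F)=\frac12\sum_j\|Y_j\|_2^2$. For all $i\in J$ and $\ell\ge0$,
\begin{equation}\label{eq:degree}
\sum_j\sum_{|w|=\ell}|F_{ij}(w)|^2\le\|Y_i\|_2^2\sum_j\|Y_j\|_2^2 .
\end{equation}
\end{lemma}
\begin{proof}
The matrix $F_0$ is half of the Gram matrix of the $Y_j$. This gives $F_0\ge0$ and the value of the trace. For $\xi\in\T$,
\[
0\le\sum_{l\in J}\sum_{v\in\Pa(o,q_l)}\Big|\sum_j\sum_{cu=v}Y_j(c)\xi_{jl}(u)\Big|^2
=\sum_{i,j,l}\ \sum_{cu=c'u'}\overline{Y_i(c)\xi_{il}(u)}\,Y_j(c')\xi_{jl}(u').
\]
If $cu=c'u'$, then either $c'=cw$ and $u=wu'$ for some path $w$, or the same holds with the roles exchanged. The two cases overlap exactly when $w$ is empty. Weighted by $\epsilon(w)$, the terms of the first kind sum to $\langle F\xi,\xi\rangle$, and those of the second kind to its conjugate. So $F$ is Herglotz. Inequality \eqref{eq:degree} follows from Cauchy--Schwarz, since $(c,w)\mapsto cw$ is injective when $|w|$ is fixed.
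\end{proof}

\subsection{Paraproducts}
Let $I$ be a finite set of admissible pairs, and put $I_r=\{i\in I:|g_i|=r\}$. Let $y$ be a finitely supported function on $\Pa(o)$. For $i\in I$, let $x_i$ be a finitely supported function on $\Pa(o,q_i)$ and let $\sigma_i$ be a function on $\Pa(q_i)$. We assume that
\begin{equation}\label{eq:normal}
\|y\|_2\le1,\qquad \sum_{i\in I_r}\|x_i\|_2^2\le1\quad\text{for every }r\ge0,
\end{equation}
and we define the \emph{paraproduct}
\[
\Pi(\sigma)=\sum_{i\in I}\ \sum_{c\in\Pa(o,q_i)}\ \sum_{w\in\Pa(q_i)}\overline{x_i(c)}\,y(cw)\,\sigma_i(w)\,\lambda(g_i\bar w).
\]

\begin{proposition}\label{prop:block}
Let $n\ge1$. Suppose that, for all $i\in I$, we have $|g_i|<n$, $|\sigma_i|\le1$, and $\sigma_i(wu)=\sigma_i(w)$ whenever $|w|\ge n$. Then
\[
\|\Pi(\sigma)\|_{\wk}\le81K|Q|^{1/2}\,n^{3/2}.
\]
\end{proposition}
\begin{proof}
Take $J=I\sqcup Q$, where each $q\in Q$ is attached to itself. Let $Y_i=n^{-1/2}x_i$ for $i\in I$, and let $Y_q$ be the restriction of $y$ to $\Pa(o,q)$ for $q\in Q$. Then $\sum_j\|Y_j\|_2^2\le2$. The element $F$ of Lemma \ref{lem:moment} is Herglotz, and $\tau(F)\le1$.

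Put $\sigma_i'=\sigma_i/\epsilon$, so that $|\sigma'_i|\le2$. For $\xi\in\T$, let $\Lambda(\xi)\in M_J(\LG)$ be the matrix whose only non-zero row has index $o$ and entries
\[
\Lambda(\xi)_{ol}=n^{1/2}\sum_{i\in I}\ \sum_{w\in\Pa(q_i,q_l)}\sigma_i'(w)\,\xi_{il}(w)\,\lambda(g_i\bar w).
\]
Then $\Pi(\sigma)=\sum_{q\in Q}\Lambda(F)_{oq}$, whence
\begin{equation}\label{eq:corner}
\|\Pi(\sigma)\|_{\wk}\le|Q|^{1/2}\|\Lambda(F)\|_{\wk}.
\end{equation}
We claim that, for $\xi\in\T$,
\begin{equation}\label{eq:two}
\|\Lambda(\xi)\|_2\le2Kn\|\xi\|_2,\qquad \|\Lambda(F\xi)-\Lambda(F)\xi\|_2\le6Kn^2\|\xi\|_2 .
\end{equation}
For the first bound, apply \eqref{eq:mult} in each column. The indices $i\in I_r$ contribute at most $2Kn^{1/2}$ times the $L^2$ norm of the corresponding rows of $\xi$. We then sum over $r<n$ by Cauchy--Schwarz.

For the second bound, the entry $(o,l)$ of $\Lambda(F\xi)-\Lambda(F)\xi$ is
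\[
n^{1/2}\sum_{i\in I}\sum_{w,u}\big(\sigma_i'(wu)-\sigma_i'(w)\big)\Big(\sum_jF_{ij}(w)\xi_{jl}(u)\Big)\lambda(g_i\bar w\bar u).
\]
The difference of symbols has modulus at most $4$, and it vanishes if $|w|\ge n$. Fix $r,\ell<n$ and keep only the terms with $i\in I_r$ and $|w|=\ell$. The path $wu$ then determines $w$ and $u$. By \eqref{eq:mult}, Cauchy--Schwarz in $j$, and \eqref{eq:degree}, these terms form a row of $L^2$ norm at most
\[
4Kn^{1/2}\Big(\sum_{i\in I_r}\sum_j\sum_{|w|=\ell}|F_{ij}(w)|^2\Big)^{1/2}\|\xi\|_2\le4\sqrt2\,K\|\xi\|_2 .
\]
There are $n^2$ pairs $(r,\ell)$, so \eqref{eq:two} is proved. By continuity, $\Lambda$ and both bounds extend to $H^2$.

Let $W=W_t$ be the Boolean transform of $F$. Then $F-FW=tW$ and $\|W\|_2\le t^{-1/2}$, so
\[
\Lambda(F)(1-W)=t\Lambda(W)+\big(\Lambda(FW)-\Lambda(F)W\big).
\]
Lemma \ref{lem:cheb} and \eqref{eq:two} now give
\[
d_s(\Lambda(F))^{1/2}\le t^{-1/2}\Big(1+\frac{2Knt+6Kn^2}{s}\Big).
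\]
Write $s=Kn^{3/2}\rho$. If $\rho\ge1$, choose $t=n\rho$. The right-hand side is then at most $(n\rho)^{-1/2}(1+8n^{1/2})\le9\rho^{-1/2}$. If $\rho<1$, we have $d_s(\Lambda(F))\le1$, because $\Lambda(F)$ has a single non-zero row. In both cases $s\,d_s(\Lambda(F))\le81Kn^{3/2}$, and \eqref{eq:corner} concludes.
\end{proof}

\begin{corollary}\label{cor:para}
Let $\alpha>3/2$. Assume \eqref{eq:normal} and, for all $i$, $w$ and $u$,
\begin{equation}\label{eq:symbol}
|\sigma_i(w)|\le(1+|g_i|)^{-\alpha},\qquad|\sigma_i(wu)-\sigma_i(w)|\le(1+|w|)^{-\alpha}.
\end{equation}
Then $\|\Pi(\sigma)\|_{\wk}$ is bounded by a constant depending only on $\alpha$, $K$ and $|Q|$.
\end{corollary}
\begin{proof}
Let $w_{\le n}$ be the prefix of $w$ of length $\min(n,|w|)$. For $k\ge0$, put $\sigma_i^k(w)=\sigma_i(w_{\le2^k})$ if $|g_i|<2^k$, and $\sigma_i^k=0$ otherwise. Put also $\sigma^{-1}=0$. The symbol $\sigma_i^k-\sigma_i^{k-1}$ vanishes unless $|g_i|<2^k$, and it depends only on the first $2^k$ edges of $w$. By \eqref{eq:symbol}, its modulus is at most $2^{-(k-1)\alpha}$. Proposition \ref{prop:block} gives
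\[
\|\Pi(\sigma^k-\sigma^{k-1})\|_{\wk}\le C\,2^{k(3/2-\alpha)}.
\]
Since $\Pi(\sigma^k)=\Pi(\sigma)$ for large $k$, the result follows from \eqref{eq:triangle}.
\end{proof}

\subsection{Proof of Theorem \ref{th:hyp}(1)}\label{sec:proofhyp}
The adjoint of $T_m$ is $T_{\bar m}$. By Lemma \ref{lem:reduction}, it suffices to bound $\|T_m(x^*y)\|_{\wk}$ for $x,y\in\C\Gamma$ with $\|x\|_2,\|y\|_2\le1$. We normalize $m$ so that $\|m\|_{(\alpha)}=(2\delta+2)^{-\alpha}$. With $\theta(r)=(1+r)^{-\alpha}$, this ensures that
\begin{equation}\label{eq:osc}
|m(a)-m(b)|\le\theta(r)\qquad\text{whenever }r\geq0\text{ and }(a|b)\ge r-2\delta-1 .
\end{equation}
We have $\|T_m(x^*)y\|_1\le1$, and
\begin{equation}\label{eq:comm}
T_m(x^*y)-T_m(x^*)y=\sum_{h,k\in\Gamma}\overline{x(h)}\,y(k)\big(m(h^{-1}k)-m(h^{-1})\big)\lambda(h^{-1}k).
\end{equation}

We cut the path representing $k$ at the point where it departs from the geodesics joining $e$ to $h$. Say that $c\in\Pa(o)$ \emph{leaves} $h$ if $(e|h)_{\bar c}>\delta$, while $(e|h)_{\bar c'}\le\delta$ for every proper prefix $c'$ of $c$. This condition involves only $c$ and $h$. The Gromov product starts at $0$ and changes by at most $1$ along an edge. Hence
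\begin{equation}\label{eq:leave}
\delta<(e|h)_{\bar c}\le\delta+1\qquad\text{if $c$ leaves $h$}.
\end{equation}
In particular only finitely many paths leave a given $h$. At most one prefix of the path of $k$ leaves $h$. We write the sum \eqref{eq:comm} as $Z_0+Z$, where $Z_0$ collects the pairs $(h,k)$ for which there is no such prefix.

\smallskip
\emph{The term $Z_0$.} Its pairs satisfy $(e|h)_k\le\delta$. For $g=h^{-1}k$ we get $(g|h^{-1})=|g|-(e|h)_k\ge|g|-\delta$. By \eqref{eq:osc} and Cauchy--Schwarz,
\[
|Z_0(g)|^2\le\theta(|g|)^2\sum_{h:\ (e|h)_{hg}\le\delta}|x(h)|^2 .
\]
Summing over $|g|=r$ with Lemma \ref{lem:count}, and then over $r$, we obtain
\[
\|Z_0\|_1^2\le\|Z_0\|_2^2\le\kappa\sum_r\theta(r)^2 .
\]

\emph{The term $Z$.} Suppose that $c$ leaves $h$. Let $q$ be the endpoint of $c$ and put $g=h^{-1}\bar c$. For $w\in\Pa(q)$, the path $cw$ is geodesic, so
\[
0=(e|\bar c\bar w)_{\bar c}\ge\min\{(e|h)_{\bar c},(h|\bar c\bar w)_{\bar c}\}-\delta .
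\]
By \eqref{eq:leave}, this forces $(h|\bar c\bar w)_{\bar c}\le\delta$. Translating by $h^{-1}$, we see that $(g,q)$ is admissible. Admissibility and \eqref{eq:leave} give, for $wu\in\Pa(q)$,
\begin{equation}\label{eq:gromov}
(g\bar w\,|\,g\bar w\bar u)\ge|g|+|w|-2\delta,\qquad (g|h^{-1})=|g|-(e|h)_{\bar c}\ge|g|-\delta-1 .
\end{equation}

Let $I$ be the finite set of the pairs $(g,q)$ obtained in this way from the support of $x$. For $i\in I$ and $c\in\Pa(o,q_i)$, put $h=\bar cg_i^{-1}$. If $c$ leaves $h$, set
\[
x_i(c)=\kappa^{-1/2}x(h),\qquad x_i'(c)=x_i(c)\,\frac{\overline{m(g_i)-m(h^{-1})}}{\theta(|g_i|)} .
\]
Otherwise set $x_i(c)=x_i'(c)=0$. For given $h$ and $r$, at most $\kappa$ paths $c$ leave $h$ and satisfy $d(h,\bar c)=r$, by \eqref{eq:leave} and Lemma \ref{lem:count}. So the family $(x_i)$ satisfies \eqref{eq:normal}. So does $(x_i')$, because $|x_i'|\le|x_i|$ by \eqref{eq:osc} and \eqref{eq:gromov}.

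For $k=\bar c\bar w$ we have $h^{-1}k=g_i\bar w$, and
\[
m(h^{-1}k)-m(h^{-1})=\big(m(g_i\bar w)-m(g_i)\big)+\big(m(g_i)-m(h^{-1})\big).
\]
Therefore $\kappa^{-1/2}Z$ is the sum of two paraproducts. The first has data $(x_i)$ and symbols $m(g_i\bar w)-m(g_i)$. The second has data $(x_i')$ and the constant symbols $\theta(|g_i|)$. By \eqref{eq:osc} and \eqref{eq:gromov}, both families of symbols satisfy \eqref{eq:symbol}. Corollary \ref{cor:para} bounds $\|Z\|_{\wk}$, and \eqref{eq:triangle} finishes the proof. \qed

\section{\texorpdfstring{$L^p$}{Lp} estimates and optimality}\label{sec:Lp}

\subsection{Proof of Theorem \ref{th:hyp}(2)}\label{sec:interp}
By duality we may assume $1<p<2$. We may also assume that $m$ is real and $\|m\|_{(\alpha)}\le1$. For small $\eta>0$, the usual chain construction \cite[Section 2.2]{BS07} gives a metric $\varrho$ on $\Gamma$ such that
\[
\tfrac14e^{-\eta(g|h)}\le\varrho(g,h)\le e^{-\eta(g|h)},\qquad g\ne h .
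\]
For $n\ge1$, set
\[
m_n(g)=\inf_{h\in\Gamma}\big\{m(h)+8e^{\eta n}\varrho(g,h)\big\}.
\]
If $h\ne g$ and $(g|h)<n$, the quantity in braces is at least $1\geq m(g)$. If $(g|h)\ge n$, it is at least $m(g)-(1+n)^{-\alpha}$. Hence
\[
0\le m-m_n\le(1+n)^{-\alpha},\qquad|m_n(g)-m_n(h)|\le8e^{\eta(n-(g|h))}.
\]
Thus $m=\sum_{k\ge0}u_k$ uniformly, where $u_0=m_1$ and $u_k=m_{2^k}-m_{2^{k-1}}$. We have $\sup|u_k|\le C2^{-k\alpha}$.

Let $\beta>3/2$. We estimate $|u_k(g)-u_k(h)|$ by $C2^{-k\alpha}$ when $(g|h)\le2^{k+1}$, and by $16e^{-\eta(g|h)/2}$ otherwise. This gives $\|u_k\|_{(\beta)}\le C2^{k(\beta-\alpha)}$. Take $1<p_0<p$ and define $\vartheta$ by $1/p=(1-\vartheta)/2+\vartheta/p_0$. Interpolating between part (1) on $L^{p_0}$ and the trivial bound on $L^2$, we obtain
\[
\|T_{u_k}\|_{L^p\to L^p}\le C\,2^{k(\vartheta\beta-\alpha)} .
\]
As $p_0\to1$ and $\beta\to3/2$, the product $\vartheta\beta$ tends to $3(1/p-1/2)<\alpha$. For a suitable choice of $p_0$ and $\beta$, the series $\sum_kT_{u_k}$ therefore converges in norm on $L^p$. \qed

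\subsection{Proof of Proposition \ref{prop:sharp}}\label{sec:sharp}
(1) Let $a,b$ be the generators, and let $m$ be the indicator of the words starting with $a^{\pm1}$. Then $\|m\|_{(\alpha)}\le2$ for all $\alpha$, condition \eqref{eq:cotlar} holds, and $T_m$ is a free Hilbert transform on $\mathcal{L}\mathbb{Z}*\mathcal{L}\mathbb{Z}$. On the subalgebra generated by $\lambda(ab)$, the operator $T_m$ is the projection onto the positive frequencies of the circle. Its norm on $L^p$ is of order $p^2/(p-1)$.

(2) By duality, assume $1<p<2$. We recall the description of the radial subalgebra of $\mathcal{L}\mathbb{F}_2$ \cite{FP83}. It is isomorphic to $L^\infty([0,\pi],\nu)$, where $d\nu$ is comparable to $\sin^2\phi\,d\phi$. For $\ell\geq1$, the $L^2$-normalized indicator of the sphere of radius $\ell$ corresponds to
\[
e_\ell(\phi)=\frac{\sqrt3}{2}\cdot\frac{\sin((\ell+1)\phi)-\frac13\sin((\ell-1)\phi)}{\sin\phi}.
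\]
Since $|e_\ell|\le2/\sin\phi$, the norms $\|e_\ell\|_{5/2}$ are bounded. H\"older's inequality and $\|e_\ell\|_2=1$ then give $\|e_\ell\|_1\ge c>0$.

Let $f$ be the indicator of $[0,1/(2n)]$. Then $\|f\|_p\le Cn^{-3/p}$. For $n\le\ell<2n$ we have $e_\ell\ge cn$ on this interval, so $\langle f,e_\ell\rangle\ge cn^{-2}$. Choose independent uniform signs $s_\ell$. Put $m(g)=n^{-\alpha}s_{|g|}$ if $n\le|g|<2n$, and $m(g)=0$ otherwise. If $(g|h)\ge2n$, then $m(g)=m(h)=0$. Hence $\|m\|_{(\alpha)}\le C$ uniformly in $n$. By the inequalities of Khintchine and Minkowski,
\[
\mathbb{E}\|T_mf\|_p\ge n^{-\alpha}\,\mathbb{E}\Big\|\sum_{\ell=n}^{2n-1}s_\ell\langle f,e_\ell\rangle e_\ell\Big\|_1\ge c\,n^{-\alpha-2}\Big(\sum_{\ell=n}^{2n-1}\|e_\ell\|_1^2\Big)^{1/2}\ge c'\,n^{-\alpha-3/2}.
\]
Some choice of signs thus gives $\|T_m\|_{L^p\to L^p}\ge c\,n^{3(1/p-1/2)-\alpha}$, which tends to infinity. By the closed graph theorem, some symbol with $\|m\|_{(\alpha)}<\infty$ is not an $L^p$ multiplier.

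If $\alpha<3/2$, this applies to all $p$ close to $1$. The resulting multiplier is bounded on $L^2$, so by Marcinkiewicz's argument it is not of weak type $(1,1)$. \qed

\end{document}
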